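\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsthm,amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
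\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{oquest}[thm]{Open question}

\title{Universality of the Ebert--van Saarloos correction: maximum and free energy of branching random walks up to order $1/n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ebert and van Saarloos predicted that Bramson's logarithmic delay of a pulled front is followed by a universal term of order $t^{-1/2}$, and Berestycki, Brunet and Derrida predicted a further universal term of order $(\log t)/t$. The known proofs concern the classical Fisher--KPP equation. We prove both predictions for general branching random walks with exponential moments and nonsingular displacements. This determines the law and the mean of the maximum, and the mean free energy at every temperature below the critical one, up to an error $O(1/n)$. At that order the expansion stops being universal. The same theorem applies to Fisher--KPP equations with nonlocal diffusion. The proof locates the front by means of the moment of order $\beta_c/\beta$ of the partition function, a quantity governed by rare events.
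\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction and results}

\subsection{Motivations}

Derrida and Spohn \cite{DS} observed that the Laplace transform of the partition function of a directed polymer on a tree, that is of a branching random walk (BRW), solves a recursion of Fisher--Kolmogorov--Petrovsky--Piskunov (FKPP) type, in which the temperature enters only through the initial condition. The free energy and the ground state energy are then positions of fronts, and their finite-size corrections describe how these fronts approach their limiting speed.

For the classical equation $\partial_tu=\partial_x^2u+u-u^2$ with step-like initial data, the position of the front is
\begin{equation}\label{eq:classical}
2t-\frac32\log t+\mathrm{const}-\frac{3\sqrt\pi}{\sqrt t}+\frac98(5-6\log2)\frac{\log t}{t}+O\Bigl(\frac1t\Bigr).
\end{equation}
The expansion up to the constant is due to Bramson \cite{Bramson}. The term in $t^{-1/2}$ was found by Ebert and van Saarloos \cite{EvS} through matched asymptotics. They predicted that it is \emph{universal}: for any pulled front, including those of difference equations and of equations with nonlocal kernels, it should depend only on the linearized equation, and neither on the nonlinearity nor on the (steep) initial condition. This is surprising, since the constant which precedes it depends on everything. Building on a solvable model of Brunet and Derrida \cite{BD}, Berestycki, Brunet and Derrida \cite{BBD1,BBD2} found the term in $(\log t)/t$ and conjectured that it is universal too.

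On the rigorous side, the Ebert--van Saarloos term was obtained for heat equations with a moving boundary by Henderson \cite{Henderson} and by Berestycki, Brunet, Harris and Roberts \cite{BBHR}, and then for the FKPP equation by Nolen, Roquejoffre and Ryzhik \cite{NRR}. Graham \cite{Graham1} proved \eqref{eq:classical} in full. All these works are specific to Brownian motion. For general BRWs, the logarithmic term is due to Addario-Berry and Reed \cite{ABR} and to Hu and Shi \cite{HuShi}. The constant order was reached by A\"id\'ekon \cite{Aidekon} for the maximum, and by Madaule \cite{Madaule} for the extremal process and the low-temperature partition functions. For nonlocal FKPP equations, the corresponding steps were taken by Graham \cite{Graham2} and Roquejoffre \cite{Roquejoffre}. To our knowledge, no vanishing term of the position has been established in either setting. Our aim is to establish the two predicted ones.

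Related quantities appear in the work of Bonnefont, Pain and Zindy \cite{BPZ} on the decorations of branching Brownian motion. They use the fact that, at inverse temperature $\beta>\beta_c=1$, a decoration acts on the partition function only through the moment of order $1/\beta$ of its own partition function. They then analyze the moments of nearby orders by splitting them according to the time at which an unlikely visit to the front takes place. Similar moments arise below for the whole tree at a finite time. The idea that rare visits to the front are responsible for the Ebert--van Saarloos term goes back to the heuristic argument of Mueller and Munier \cite{MM}; see also Maillard and Pain \cite{MP}.

\subsection{Definitions and some results}

\paragraph{The branching random walk.}
Let $\cL=(\ell_1,\dots,\ell_N)$ be a finite point process on $\R$. We start with one particle at the origin. At each generation, every particle is replaced by children whose displacements form an independent copy of $\cL$. We write $V(w)$ for the position of a particle $w$ and $|w|$ for its generation. We assume that
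\begin{equation}\label{eq:ass1}
N\ge1\text{ a.s.},\qquad 1<\E[N]<\infty,\qquad \E\Bigl[\sum_i|\ell_i|\Bigr]<\infty,
\end{equation}
and we work in the boundary case
\begin{equation}\label{eq:ass2}
\E\Bigl[\sum_i\e^{\ell_i}\Bigr]=1,\qquad \E\Bigl[\sum_i\ell_i\e^{\ell_i}\Bigr]=0.
\end{equation}
This is the usual normalization. If $\Lambda(\beta)=\log\E[\sum_i\e^{\beta\ell_i}]$ and $\beta_c\Lambda'(\beta_c)=\Lambda(\beta_c)$, it is achieved by replacing $\ell_i$ with $\beta_c\ell_i-\Lambda(\beta_c)$. Finally, we assume that, for some $\eta\in(0,1/2]$,
\begin{equation}\label{eq:ass3}
\E\Bigl[\Bigl(\sum_i\bigl(\e^{(1-\eta)\ell_i}+\e^{(1+\eta)\ell_i}\bigr)\Bigr)^{1+\eta}\Bigr]<\infty,
\qquad\text{and}\qquad
\E\Bigl[\sum_i\delta_{\ell_i}\Bigr]\text{ is nonsingular},
\end{equation}
where \emph{nonsingular} means having a nonzero absolutely continuous part. The displacements of siblings may depend on each other and on $N$. We set
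\[
\sigma^2\coloneqq\E\Bigl[\sum_i\ell_i^2\e^{\ell_i}\Bigr],\qquad
\kappa\coloneqq\E\Bigl[\sum_i\ell_i^3\e^{\ell_i}\Bigr].
\]
In the original variables, $\sigma^2=\beta_c^2\Lambda''(\beta_c)$ and $\kappa=\beta_c^3\Lambda'''(\beta_c)$.

Let $M_n\coloneqq\max_{|w|=n}V(w)$ and $m_n\coloneqq-\frac32\log(n+1)$. The derivative martingale $-\sum_{|w|=n}V(w)\e^{V(w)}$ converges a.s.\ to a limit $D_\infty>0$. A\"id\'ekon \cite{Aidekon} proved, under weaker assumptions than ours, that there is $C_\star>0$ such that
\begin{equation}\label{eq:Aidekon}
\P(M_n\le m_n+x)\xrightarrow[n\to\infty]{}\E\bigl[\exp(-C_\star\e^{-x}D_\infty)\bigr],\qquad x\in\R.
\end{equation}

\paragraph{Partition functions and fronts.}
The partition function is $Z_n(\beta)\coloneqq\sum_{|w|=n}\e^{\beta V(w)}$, and the low-temperature phase is $\beta>1$. By the branching property, both sequences
\begin{equation}\label{eq:two_fronts}
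u_n(x)=\P(M_n>x)\qquad\text{and}\qquad u_n(x)=1-\E\bigl[\exp(-\e^{-\beta x}Z_n(\beta))\bigr]
\end{equation}
satisfy $u_{n+1}=\cT u_n$, where
\begin{equation}\label{eq:T_BRW}
\cT u(x)\coloneqq1-\E\Bigl[\prod_i\bigl(1-u(x-\ell_i)\bigr)\Bigr].
\end{equation}

\paragraph{Notation.}
Positive constants $C,c,L$ may vary from one occurrence to the next. They may depend on the model, on the initial condition and on a small parameter $\lambda$, but not on time or position. We write $\norm f_\infty$ for the supremum of $|f|$ over all of $\R$, and
\[
\norm f_{(\lambda)}\coloneqq\sup_{x\in\R}\e^{-\lambda x}|f(x)|,\qquad
\cN_\lambda(f)\coloneqq\norm f_{(\lambda/2)}+\norm f_{(2\lambda)},\qquad
\hat f(z)\coloneqq\int_\R\e^{zx}f(x)\diff x.
\]
For $j\in\Z$ and $b>0$, we let $\langle j\rangle\coloneqq1+|j|$, and $j_+^{-b}$ stands for $j^{-b}$ if $j\geq1$ and for $0$ otherwise.

\subsection{Main results}

All our results involve the function
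\begin{equation}\label{eq:fm}
\fm(t)\coloneqq-\frac32\log t-\frac{3\sqrt{2\pi}}{\sigma\sqrt t}
+\left(\frac{9(5-6\log2)}{4\sigma^2}+\frac{3\kappa}{4\sigma^4}\right)\frac{\log t}{t}.
\end{equation}
For $\sigma^2=2$ and $\kappa=0$, its coefficients are those of \eqref{eq:classical}.

\paragraph{Maximum and free energy.}
The first theorem shows in particular that the error in \eqref{eq:Aidekon} is exactly of order $n^{-1/2}$, and that it is a pure translation up to order $1/n$.

\begin{thm}[BRW case]\label{thm:max}
Assume \eqref{eq:ass1}--\eqref{eq:ass3}. As $n\to\infty$,
\[
\sup_{x\in\R}\abs{\P(M_n\le\fm(n)+x)-\E\bigl[\exp(-C_\star\e^{-x}D_\infty)\bigr]}=O(1/n),
\]
and there is $c_\infty\in\R$ such that $\E[M_n]=\fm(n)+c_\infty+O(1/n)$.
\end{thm}

The same corrections appear in the whole low-temperature phase.

\begin{thm}[BRW case]\label{thm:free}
Assume \eqref{eq:ass1}--\eqref{eq:ass3} and let $\beta>1$. There are $c_\beta\in\R$ and $C_\beta>0$ such that, as $n\to\infty$,
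\[
\frac1\beta\E[\log Z_n(\beta)]=\fm(n)+c_\beta+O(1/n)
\]
and
\[
\sup_{\theta\ge0}\abs{\E\bigl[\exp(-\theta\e^{-\beta\fm(n)}Z_n(\beta))\bigr]-\E\bigl[\exp(-C_\beta\theta^{1/\beta}D_\infty)\bigr]}=O(1/n).
\]
\end{thm}

\begin{rem}
A term of order $1/n$ in the position cannot be universal, because using $u_1$ instead of $u_0$ as initial condition changes it by $-3/(2n)$.
\end{rem}

\paragraph{Nonlocal FKPP equations.}
The proof applies to nonlinearities which do not come from a branching mechanism. Let $X$ be a L\'evy process such that $X_1$ has a nonsingular law and exponential moments of all orders. Let $f\in C^2([0,1])$ satisfy $f(0)=f(1)=0$ and $f'(u)<f'(0)$ for $u\in(0,1]$. We consider the equation $\partial_tu=\mathcal Au+f(u)$, where $\mathcal A$ is the generator of $-X$, in its mild form
\begin{equation}\label{eq:KPP}
u(t,x)=\E[u(0,x-X_t)]+\int_0^t\E\bigl[f(u(t-s,x-X_s))\bigr]\diff s.
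\end{equation}
Put $\Lambda(\beta)=f'(0)+\log\E[\e^{\beta X_1}]$. We assume the normalization $\Lambda(1)=\Lambda'(1)=0$, and set $\sigma^2=\Lambda''(1)$ and $\kappa=\Lambda'''(1)$. After a change of scale and of frame, this covers for instance $\partial_tu=J*u-u+f(u)$ for any symmetric, compactly supported probability density $J$.

\begin{thm}[Integro-differential case]\label{thm:KPP}
Equation \eqref{eq:KPP} has a stationary solution $\omega$, with $\liminf_{-\infty}\omega>0$ and $\lim_{+\infty}\omega=0$, such that the following holds. Let $u(0,\cdot)\colon\R\to[0,1]$ be a Borel function with $\liminf_{x\to-\infty}u(0,x)>0$ and $u(0,x)\le C\e^{-\beta x}$ for some $\beta>1$. Then there is a function $\mu(t)=\fm(t)+\mathrm{const}+O(1/t)$ such that, for every $A>0$, as $t\to\infty$,
\[
\sup_{x\ge-A}\abs{u(t,\mu(t)+x)-\omega(x)}=O(1/t).
\]
\end{thm}

\paragraph{Ideas of the proof.}
For the second front in \eqref{eq:two_fronts} and small $z$, one has
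\[
\int_\R\e^{(1+z)x}u_n(x)\diff x=\frac{1}{1+z}\,\Gamma\Bigl(1-\frac{1+z}\beta\Bigr)\,\E\bigl[Z_n(\beta)^{(1+z)/\beta}\bigr].
\]
These are the finite-size versions of the moments studied in \cite{BPZ}, and they too are carried by rare events: $Z_n(\beta)^{1/\beta}$ is typically of order $n^{-3/2}$, while its mean is of order $n^{-1/2}$. At $z=0$ we write the integral as $\sum_{k\ge n}a_k$, where $a_k$, of order $k^{-3/2}$, is the mass absorbed by the front at time $k$. We then \emph{define} the position of the front as $\mu_n=\log a_n$.

The same decomposition for $z\ne0$ is a discrete form of the identity from which Berestycki, Brunet and Derrida \cite{BBD2} derived their predictions, by postulating an expansion and cancelling singularities. Our computation of the two constants in Section~\ref{sec:constants} is theirs. What has to be proved is that the shape of the front converges fast enough and that an expansion exists. For the first point, we note that $u_{n+1}-u_n$ is transported by a killed random walk, and we bound it with a reflection argument. For the second, we invert the identity and obtain an equation for $a_n$ which can be iterated.

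We do not treat lattice walks, for which \eqref{eq:Aidekon} already fails, nor fronts without a comparison principle. Another natural problem concerns log-correlated fields without an exact tree structure.

\begin{oquest}
Does the expected maximum of the two-dimensional discrete Gaussian free field in a box of side $N$ have an Ebert--van Saarloos term of order $(\log N)^{-1/2}$?
\end{oquest}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces a general class of recursions, states the theorem behind the results above and collects random walk estimates. This theorem is proved in Section~\ref{sec:shape} for the shape of the front and in Section~\ref{sec:position} for its position. Theorems~\ref{thm:max}, \ref{thm:free} and~\ref{thm:KPP} are deduced in Section~\ref{sec:applications}. Appendix~\ref{app} contains the expansion of a Fourier integral.

\section{Preliminaries}\label{sec:prelim}

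\subsection{The general case}

Let $\nu$ be a centered nonsingular probability measure on $\R$, with variance $\sigma^2$ and third moment $\kappa$. We assume that $\phi(z)\coloneqq\int\e^{zy}\nu(\diff y)$ converges for $|\re z|\le\eta$, where $\eta\in(0,1/2]$. Set $Pf(x)\coloneqq\int f(x-y)\nu(\diff y)$, so that $\widehat{Pf}=\phi\hat f$. Let $\cU$ be the set of Borel functions from $\R$ to $[0,1]$ and, for $u\in\cU$, let $v[u](x)\coloneqq\e^xu(x)$.

\begin{defi}\label{def:KPP}
A map $\cT\colon\cU\to\cU$ is a \emph{KPP recursion} if it commutes with translations, if $\cT0=0$, and if one can associate with each pair $u,u'\in\cU$, compatibly with translations, a Borel function $p\colon\R^2\to[0,1]$ such that the following holds.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} With $K_{u,u'}f(x)\coloneqq\int p(x,y)f(x-y)\nu(\diff y)$ and $Q_{u,u'}\coloneqq P-K_{u,u'}$,
\[
v[\cT u]-v[\cT u']=Q_{u,u'}\bigl(v[u]-v[u']\bigr).
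\]
\item\label{H2} For every $A>0$ there is $C$ such that, if $u(x),u'(x)\le A\e^{-(1-\eta)x}$ for all $x$, then $\int p(x,y)\nu(\diff y)\le C\e^{-\eta x/2}$ for $x\ge0$.
\item\label{H3} For every $a>0$ there are $L>0$ and a compactly supported function $p_0\ge0$ with $\int p_0\diff\nu>0$ such that, if $u\ge a$ on $(-\infty,0]$, then $p(x,y)\ge p_0(y)$ for all $x\le-L$ and $y\in\R$.
\end{enumerate}
\end{defi}

In words, the difference of two solutions is transported by a random walk which is killed behind the front and almost free ahead of it.

\begin{thm}[General case]\label{thm:general}
Let $\cT$ be a KPP recursion and $u_n=\cT^nu_0$. Assume that $u_0(x)\le C\e^{-\beta x}$ for some $\beta>1$ and that, for some $a,L>0$,
\begin{equation}\label{eq:lower}
u_n\ge a\quad\text{on }(-\infty,m_n-L],\qquad\text{for all }n\ge0.
\end{equation}
Then there are a fixed point $\omega$ of $\cT$, which does not depend on $u_0$, and a sequence
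\begin{equation}\label{eq:position}
\mu_n=\fm(n)+\mathrm{const}+O(1/n)
\end{equation}
such that, for every small enough $\lambda>0$,
\begin{equation}\label{eq:shape}
\abs{u_n(\mu_n+x)-\omega(x)}\le\frac C{\langle n\rangle}\,\e^{-(1-\lambda)x},\qquad n\ge0,\ x\in\R.
\end{equation}
\end{thm}

We denote the nonlinear term and the time increment by
\[
g[u]\coloneqq Pv[u]-v[\cT u]=K_{u,0}v[u]\ge0,\qquad d[u]\coloneqq v[\cT u]-v[u].
\]
Replacing $u$ by $u(\cdot+m)$ turns each function $h\in\{v[u],g[u],d[u]\}$ into $\e^{-m}h(\cdot+m)$. By \ref{H1},
\begin{equation}\label{eq:g_diff}
g[u]-g[u']=K_{u,u'}\bigl(v[u]-v[u']\bigr).
\end{equation}
If $u,u'$ are as in \ref{H2} and $0<\lambda\le\eta/8$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:K}
\abs{K_{u,u'}f(x)}\le\norm f_{(\lambda)}\e^{\lambda x}\Bigl(\phi(-2\lambda)\int p(x,y)\nu(\diff y)\Bigr)^{1/2}\le C\norm f_{(\lambda)}\e^{-\lambda|x|}.
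\end{equation}
Since $u,u'\le1$, this applies whenever $\norm{v[u]}_{(\lambda)}$ and $\norm{v[u']}_{(\lambda)}$ are bounded by a constant.

\subsection{Estimates on the free random walk}

We write $\nu=\nu_1+\nu_2$, where $\nu_1$ and $\nu_2$ are nonnegative measures and $\nu_1\ne0$ has a bounded, compactly supported density. Correspondingly, $\phi=\phi_1+\phi_2$. The function $\phi_1$ is square integrable on vertical lines. Moreover $\phi_2(0)<1$, $\sup_{|\theta|\ge\varepsilon}|\phi(i\theta)|<1$ for every $\varepsilon>0$, and $|\phi(i\theta)|\le\e^{-c\theta^2}$ for $|\theta|\le1$.

\begin{lem}\label{lem:free}
For every bounded integrable Borel function $f$ and every $j\ge1$,
\begin{align}
\norm{P^jf}_\infty&\le Cj^{-1/2}\norm f_1+C\e^{-cj}\norm f_\infty,\label{eq:free1}\\
\norm{P^j(P-1)f}_\infty&\le Cj^{-3/2}\norm f_1+C\e^{-cj}\norm f_\infty.\label{eq:free2}
\end{align}
If $\lambda>0$ and $|f(x)|\le\e^{-\lambda|x|}$ for all $x$, then for every $j\ge0$,
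\begin{equation}\label{eq:reflection}
\sup_{x\in\R}\abs{P^jf(x)-P^jf(-x)}\le\frac C{j+1}.
\end{equation}
\end{lem}

\begin{proof}
The measure $\nu^{*j}-\nu_2^{*j}=\nu_1*\sum_{l<j}\nu^{*l}*\nu_2^{*(j-1-l)}$ has a square integrable density. Hence its convolution with $f$ is given at every point by Fourier inversion. For $|\theta|\ge1$, its Fourier transform is at most $C\e^{-cj}|\phi_1(i\theta)|$ in modulus. Since $\nu_2^{*j}$ has mass $\phi_2(0)^j$, the Cauchy--Schwarz inequality gives, uniformly in $x$,
\[
P^jf(x)=\frac1{2\pi}\int_{-1}^1\phi(i\theta)^j\hat f(i\theta)\e^{-i\theta x}\diff\theta+O\bigl(\e^{-cj}(\norm f_1+\norm f_\infty)\bigr).
\]
This implies \eqref{eq:free1}, and also \eqref{eq:free2} because $|\phi(i\theta)-1|\le C\theta^2$. In the setting of \eqref{eq:reflection}, we have $|\hat f(i\theta)-\hat f(-i\theta)|\le C|\theta|$ and, as $\nu$ is centered, $|\phi(i\theta)-\phi(-i\theta)|\le C|\theta|^3$. So the left-hand side of \eqref{eq:reflection} is at most $C\int_{-1}^1(|\theta|+j|\theta|^3)\e^{-cj\theta^2}\diff\theta+C\e^{-cj}$.
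\end{proof}

We also need an inverse of $P-1$ which preserves decay at $-\infty$. Its construction is in the spirit of Stone's decomposition of the renewal measure \cite{Stone}.

\begin{lem}\label{lem:G}
For every small enough $\lambda>0$, there is a linear map $G$, defined on the Borel functions $f$ with $\cN_\lambda(f)<\infty$, such that
\[
\norm{Gf}_{(\lambda)}\le C\cN_\lambda(f)\qquad\text{and}\qquad(P-1)Gf=G(P-1)f=f.
\]
If moreover $|f(x)|\le C\e^{-2\lambda|x|}$ and $\int f=0$, then $Gf$ is bounded.
\end{lem}

\begin{proof}
We have $|\phi(t+i\theta)-\phi(i\theta)|\le C|t|$ for small real $t$, uniformly in $\theta$. So, for small $\lambda$, the only zero of $\phi-1$ in the strip $|\re z|\le\lambda$ is the double zero at the origin, and $|\phi-1|$ is bounded from below at infinity in this strip. We may also assume that $\phi_2<1$ on $[-2\lambda,2\lambda]$. Let $G_0f\coloneqq\sum_{j\ge0}\nu_2^{*j}*f$ and
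\[
Gf(x)\coloneqq-G_0f(x)+\frac1{2\pi i}\int_{\re z=-\lambda}\frac{\phi_1(z)\hat f(z)}{(1-\phi_2(z))(\phi(z)-1)}\,\e^{-zx}\diff z.
\]
The operator $G_0$ is bounded for $\cN_\lambda$ and for $\norm\cdot_\infty$. Since $\e^{-\lambda x}|f(x)|\le\cN_\lambda(f)\e^{-\lambda|x|/2}$, the $L^2$ norm of $\hat f$ on the contour is at most $C\cN_\lambda(f)$. The integral therefore converges absolutely, and $\norm{Gf}_{(\lambda)}\le C\cN_\lambda(f)$.

Applying $P-1$ to the first term gives $f-\nu_1*G_0f$. Applying it to the second term multiplies the integrand by $\phi(z)-1$, which gives the continuous function $\nu_1*G_0f$ by Fourier inversion. Thus $(P-1)Gf=f$, and $G$ commutes with $P$ by its definition.

Under the last assumption, $\hat f$ is holomorphic for $|\re z|<2\lambda$ and vanishes at $0$. By the Riemann--Lebesgue lemma we can move the contour to $\re z=\lambda$, crossing at most a simple pole at $0$. The integral is then a constant plus $O(\e^{-\lambda x})$. As it is also $O(\e^{\lambda x})$, it is bounded.
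\end{proof}

\subsection{Estimates on the killed random walk}

We use the following classical ballot estimate, see \cite{Kozlov,Mallein}. If $S$ is a centered random walk with finite positive variance and $S_0=0$, then
\begin{equation}\label{eq:ballot}
\P\bigl(S_j\ge-x-\tfrac32\log(j+1)\text{ for all }j\le n\bigr)\le\frac{C(1+x)}{\sqrt n},\qquad x\ge0,\ n\ge1.
\end{equation}
Fix $p_0$ as in \ref{H3} and let $c_0\coloneqq\int p_0\diff\nu$. Consider an operator $Qf(x)=\int(1-p(x,y))f(x-y)\nu(\diff y)$ with $0\le p\le1$. We say that $Q$ \emph{kills below $m$} if $p(x,y)\ge p_0(y)$ whenever $x\le m$.

\begin{lem}\label{lem:killed}
The following holds for $n\geq1$ and for $\lambda>0$ small enough in terms of $\nu$ and $c_0$.
\begin{enumerate}
\item\label{it:mass} If $Q_j$ kills below $m_j$ for every $j\ge0$, then $\norm{Q_{n-1}\cdots Q_0f}_1\le Cn^{-1/2}\int(1+x_+)|f(x)|\diff x$.
\item\label{it:local} If $Q_1,\dots,Q_n$ kill below $0$, then $Q_n\cdots Q_1\1(x)\le Cn^{-1/2}(1+x_+)$ and
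\[
\norm{Q_n\cdots Q_1f}_{(\lambda)}\le Cn^{-1/2}\norm f_\infty+\e^{-cn}\norm f_{(\lambda)}.
\]
\item\label{it:green} Assume that $Q$ kills below $0$, that $h$ is bounded with $\norm h_{(\lambda)}<\infty$, and that $|h-Qh|(x)\le\e^{-\lambda|x|}$ for all $x$. Then $\norm h_{(\lambda)}\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with a survival estimate. Let $b_j=0$ for all $j$, or $b_j=m_j$ for all $j$. Consider a walk $S$ started at $x$, whose steps have law $\nu$ or its reflection. Suppose that, whenever $S_j\le b_j$, it is killed at the next step with conditional probability at least $c_0$. Let $T$ be the killing time, and let $\tau_1<\tau_2<\cdots$ be the times $j\geq0$ at which the unkilled walk satisfies $S_j\le b_j$. Then $\P(T>\tau_l)\le(1-c_0)^{l-1}$ and
\[
T\wedge n\le\tau_1\wedge n+\sum_{l\ge1}\1_{\{T>\tau_l\}}\bigl((\tau_{l+1}-\tau_l)\wedge n\bigr).
\]
We have $b_{i+j}\ge b_i+m_j$. So \eqref{eq:ballot} shows that $\E[\tau_1\wedge n]\le C(1+x_+)\sqrt n$, and that the conditional mean of $(\tau_{l+1}-\tau_l)\wedge n$ given the past at time $\tau_l$ is at most $C\sqrt n$. Markov's inequality yields
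\begin{equation}\label{eq:survival}
\P(T>n)\le Cn^{-1/2}(1+x_+).
\end{equation}

\emph{Part} \ref{it:mass}. The adjoint of $Q_j$ moves a particle from $x$ to $x+y$ and kills it with probability $p(x+y,y)$. As $p_0$ has compact support, this probability is at least $p_0(y)$ for $x\le m_j-L$, where $L$ is a constant. It remains to apply \eqref{eq:survival} after a translation by $L$.

\emph{Part} \ref{it:local}. The first bound is \eqref{eq:survival}. Take $\lambda$ so small that $\int|\e^{-\lambda y}-1|\nu(\diff y)\le c_0/2$. If $Q$ kills below $0$, then
\begin{equation}\label{eq:left}
\e^{-\lambda x}|Qf(x)|\le(1-c_0/2)\norm f_{(\lambda)},\qquad x\le0.
\end{equation}
Using the first bound for $x>0$, we see that $s_j\coloneqq\norm{Q_j\cdots Q_1f}_{(\lambda)}$ satisfies
\[
s_j\le\max\bigl(Cj^{-1/2}\norm f_\infty,\,(1-c_0/2)s_{j-1}\bigr).
\]
The second bound follows by iteration.

\emph{Part} \ref{it:green}. Since $\phi(\lambda)>1$, we can fix $L>0$ such that $\int\e^{\lambda(y\wedge L)}\nu(\diff y)>1$. Let $\psi(x)\coloneqq1\wedge\e^{-\lambda(x+L)}$ and $W\coloneqq2/c_0-\psi>0$. For $x>0$ we have $W-QW\ge P\psi-\psi\ge c\psi$. For $x\le0$ we have $W-QW\ge2/c_0-1-2(1-c_0)/c_0=1$. Hence $|h-Qh|\le C(W-QW)$, and by iteration $|h|\le Q^j|h|+CW$ for all $j$. By Part~\ref{it:local}, $Q^j|h|\to0$ pointwise, so $\norm h_\infty\le C$. Together with \eqref{eq:left}, this gives $\norm h_{(\lambda)}\le\max(C,(1-c_0/2)\norm h_{(\lambda)}+1)$, and the result follows.
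\end{proof}

\section{Shape of the front}\label{sec:shape}

In Sections~\ref{sec:shape} and~\ref{sec:position}, the assumptions of Theorem~\ref{thm:general} are in force and $\lambda>0$ is any small enough number. We write $v_n=v[u_n]$, $g_n=g[u_n]$ and $d_n=d[u_n]$, so that
\begin{equation}\label{eq:recursion}
v_{n+1}=Pv_n-g_n=v_n+d_n.
\end{equation}
The position of the front is defined by
\[
a_n\coloneqq\int_\R g_n(x)\diff x,\qquad\mu_n\coloneqq\log a_n.
\]

\subsection{First bounds}

\begin{lem}[General case]\label{lem:apriori}
For all $n\ge0$ and $x\in\R$, we have $\norm{v_n}_1\le C\langle n\rangle^{-1/2}$, $\norm{v_n}_\infty\le C\langle n\rangle^{-1}$,
\[
v_n(m_n+x)\le C\langle n\rangle^{-3/2}\e^{\lambda x},\qquad g_n(m_n+x)\le C\langle n\rangle^{-3/2}\e^{-\lambda|x|},\qquad|\mu_n-m_n|\le C.
\]
\end{lem}

\begin{proof}
We have $v_{n+1}=Q_{u_n,0}v_n$, and $Q_{u_n,0}$ kills below $m_n-L$ by \eqref{eq:lower} and \ref{H3}. As $v_0$ decays exponentially on both sides, the first bound follows from Lemma~\ref{lem:killed}.\ref{it:mass}. Let $r=\lfloor n/2\rfloor$. Since $v_n\le P^{n-r}v_r$ and $\norm{v_r}_\infty\le\norm{v_0}_\infty$, the second bound follows from \eqref{eq:free1}.

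Next, $v_r(m_n+x)\le\min(C,\e^x)\le C\e^{\lambda x}$, and the operators $Q_{u_j,0}$ with $r\le j<n$ all kill below $m_n-L$. So Lemma~\ref{lem:killed}.\ref{it:local} gives the third bound. It says that $\norm{v[u_n(m_n+\cdot)]}_{(\lambda)}\le C$, hence \eqref{eq:K} applies and gives the fourth one. In particular $a_n\le C\e^{m_n}$. Finally, by \eqref{eq:lower} and \ref{H3}, $g_n(x)\ge a\e^x\int p_0(y)\e^{-y}\nu(\diff y)$ for $x\le m_n-L$, with a larger $L$. Thus $a_n\ge c\,\e^{m_n}$.
\end{proof}

\subsection{Time increments}

The next proposition is the main estimate of this section. It gains a full factor $1/n$ over the bound on $v_n$.

\begin{prop}[General case]\label{prop:increments}
For all $n\ge0$ and $x\in\R$,
\[
|d_n(m_n+x)|\le C\langle n\rangle^{-5/2}\e^{\lambda x},\qquad|a_{n+1}-a_n|\le C\langle n\rangle^{-5/2},\qquad|\mu_{n+1}-\mu_n|\le C\langle n\rangle^{-1}.
\]
\end{prop}

\begin{proof}
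Let $\delta_n\coloneqq\norm{d_n(m_n+\cdot)}_{(\lambda)}$, which is bounded by Lemma~\ref{lem:apriori}, and let $h_n\coloneqq g_{n+1}-g_n$. By \ref{H1} and \eqref{eq:recursion},
\begin{equation}\label{eq:d}
d_{n+1}=Q_{u_{n+1},u_n}d_n=Pd_n-h_n,
\end{equation}
and by \eqref{eq:g_diff} and \eqref{eq:K},
\begin{equation}\label{eq:h}
|h_n(m_n+x)|\le C\delta_n\e^{-\lambda|x|}.
\end{equation}
Let $n\ge2$ and $r=\lfloor n/2\rfloor$, and note that $|m_k-m_n|\le C$ for $r\le k\le n$. The first form of \eqref{eq:d} and Lemma~\ref{lem:killed}.\ref{it:local} give
\begin{equation}\label{eq:far_to_near}
\delta_n\le Cn^{-1/2}\norm{d_r}_\infty+C\e^{-cn}.
\end{equation}
For a bound in the other direction, we use the second form of \eqref{eq:d} and the identity $d_r=(P-1)v_r-g_r$ to write
\[
d_n=P^{n-r}(P-1)v_r-P^{n-r}g_r-\sum_{k=r}^{n-1}P^{n-1-k}h_k.
\]
The first two terms are $O(n^{-2})$ uniformly in space, by \eqref{eq:free1}, \eqref{eq:free2} and Lemma~\ref{lem:apriori}. The sum is almost symmetric about $m_n$, by \eqref{eq:h} and \eqref{eq:reflection}. More precisely,
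\[
|d_n(m_n+x)-d_n(m_n-x)|\le Cn^{-2}+C\sum_{k=r}^{n-1}\frac{\delta_k}{n-k}.
\]
For $x\ge0$ we have $|d_n(m_n-x)|\le\delta_n$. Therefore,
\begin{equation}\label{eq:near_to_far}
\norm{d_n}_\infty\le Cn^{-2}+C(\log n)\max_{r\le k\le n}\delta_k.
\end{equation}
Inserting \eqref{eq:near_to_far} at time $r$ into \eqref{eq:far_to_near}, we obtain for $n\geq4$
\[
\langle n\rangle^{5/2}\delta_n\le C+C\,\frac{\log n}{\sqrt n}\,\max_{k\le n/2}\langle k\rangle^{5/2}\delta_k.
\]
The factor in front of the maximum tends to $0$, so $\langle n\rangle^{5/2}\delta_n$ is bounded. The two other claims follow from $a_{n+1}-a_n=\int h_n$, from \eqref{eq:h} and from $a_n\ge c\langle n\rangle^{-3/2}$.
\end{proof}

\subsection{Convergence to the traveling wave}

We now show that two approximate fixed points of $\cT$ with the same position are close.

\begin{lem}[General case]\label{lem:stability}
Let $a,A>0$, and let $\lambda$ be small enough in terms of $\cT$ and $a$. There is $C$ such that the following holds. If $u,u'\in\cU$ satisfy
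\[
\cN_\lambda(v[u])\le A,\qquad\cN_\lambda(v[u'])\le A,\qquad u\ge a\text{ on }(-\infty,-A],\qquad\int g[u]=\int g[u'],
\]
then $\norm{v[u]-v[u']}_{(\lambda)}\le C\cN_\lambda(d[u]-d[u'])$.
\end{lem}

\begin{proof}
Write $w=v[u]-v[u']$, $f=d[u]-d[u']$, $K=K_{u,u'}$ and $Q=Q_{u,u'}$. By \ref{H1}, $(P-1)w=Kw+f$. By \eqref{eq:g_diff} and \eqref{eq:K}, $Kw$ has integral zero and $|Kw(x)|\le C\e^{-2\lambda|x|}$. Lemma~\ref{lem:G} then shows that $w=h+Gf$, where $h\coloneqq GKw$ is bounded and $\norm h_{(\lambda)}<\infty$. Moreover $(P-1)h=Kw=Kh+KGf$. Hence, by \eqref{eq:K} again,
\[
|h-Qh|(x)=|KGf(x)|\le C\cN_\lambda(f)\e^{-\lambda|x|}.
\]
The operator $Q$ kills below $-A-L$, so Lemma~\ref{lem:killed}.\ref{it:green} gives $\norm h_{(\lambda)}\le C\cN_\lambda(f)$. The same bound holds for $Gf$, and the result follows.
\end{proof}

We call \emph{wave} a fixed point $\omega$ of $\cT$ such that $\liminf_{-\infty}\omega>0$ and $\norm{v[\omega]}_{(\lambda)}<\infty$ for all small $\lambda$. By \ref{H3} and \eqref{eq:K}, a wave satisfies $0<\int g[\omega]<\infty$, so one of its translates satisfies $\int g[\omega]=1$. Lemma~\ref{lem:stability} thus shows that there is at most one wave up to translation.

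\begin{cor}[General case]\label{cor:shape}
There is a unique wave $\omega$ with $\int g[\omega]=1$, and \eqref{eq:shape} holds. Moreover, the probability densities $\gamma_n\coloneqq a_n^{-1}g_n(\mu_n+\cdot)$ and $\gamma\coloneqq g[\omega]$ satisfy
\begin{equation}\label{eq:gamma}
|\gamma_n(x)-\gamma(x)|\le C\langle n\rangle^{-1}\e^{-\lambda|x|},\qquad\gamma(x)\le C\e^{-\lambda|x|}.
\end{equation}
\end{cor}

\begin{proof}
Let $\tilde u_n\coloneqq u_n(\mu_n+\cdot)$, so that $g[\tilde u_n]=\gamma_n$ has integral $1$. Lemma~\ref{lem:apriori} and Proposition~\ref{prop:increments}, used with $\lambda/2$ and $2\lambda$, give $\cN_\lambda(v[\tilde u_n])\le C$ and $\cN_\lambda(d[\tilde u_n])\le C/\langle n\rangle$. By Lemma~\ref{lem:stability},
\[
\norm{v[\tilde u_n]-v[\tilde u_{n'}]}_{(\lambda)}\le C/\langle n\rangle,\qquad n'\ge n.
\]
So $\tilde u_n$ has a pointwise limit $\omega$, and \eqref{eq:shape} holds. By \ref{H1}, $|v[\cT\tilde u_n]-v[\cT\omega]|\le P|v[\tilde u_n]-v[\omega]|\to0$. Hence $d[\omega]=\lim d[\tilde u_n]=0$, and $\omega$ is a wave. Finally, \eqref{eq:gamma} follows from \eqref{eq:g_diff} and \eqref{eq:K}, and it implies $\int\gamma=1$.
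\end{proof}

\section{Position of the front}\label{sec:position}

It remains to prove \eqref{eq:position}.

\subsection{An equation for the position}

Fix a small $\lambda$, and a closed disc $\D=\{|z|\le\varrho\}$ with $\varrho\le1/6$. We take $\varrho$ so small that $\log\phi$, $\hat v_0$, $\h at\gamma$ and all the $\hat\gamma_k$ are holomorphic near $\D$, and that $|\hat\gamma|\ge1/2$ on $\D$. We write $\norm F$ for the supremum of $|F|$ on $\D$, and set
\[
B\coloneqq\frac{\phi\,\hat v_0}{\hat\gamma},\qquad\varepsilon_k\coloneqq\frac{\hat\gamma_k}{\hat\gamma}-1.
\]
By Corollary~\ref{cor:shape}, $\varepsilon_k(0)=0$ and $\norm{\varepsilon_k}\le C/\langle k\rangle$. The following identity is the discrete counterpart of the relation in \cite{BBD2}.

\begin{lem}[General case]\label{lem:identity}
If $z\in\D$, $\re z\le0$ and $|\phi(z)|\ge1$, then
\begin{equation}\label{eq:identity}
\sum_{k\ge0}\phi(z)^{-k}a_k\e^{z\mu_k}\bigl(1+\varepsilon_k(z)\bigr)=B(z).
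\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:recursion}, $\hat v_0(z)=\phi(z)^{-n}\hat v_n(z)+\sum_{k<n}\phi(z)^{-k-1}\hat g_k(z)$. Since $v_n(x)\le\e^x$, we have $|\hat v_n(z)|\le\e^{\varrho L}\norm{v_n}_1+C\e^{-(1-\varrho)L}$ for every $L>0$, and therefore $\hat v_n(z)\to0$. We conclude with $\hat g_k(z)=a_k\e^{z\mu_k}\hat\gamma_k(z)$.
\end{proof}

We want to extract the $n$-th term of this series. Near the origin, the equation $\log\phi(z)=\xi^2$ has a holomorphic solution $z(\xi)=-\sqrt2\,\xi/\sigma+O(\xi^2)$. For small real $\tau$, let $z_\tau\coloneqq z(\sqrt{i\tau})$, with the principal square root. Then $\phi(z_\tau)=\e^{i\tau}$ and $\re z_\tau\le0$. Fix a smooth even function $\chi$, equal to $1$ near $0$ and supported in a small enough interval. For $F$ holomorphic near $\D$ and $j\in\Z$, define
\[
[F]_j\coloneqq\frac1{2\pi}\int_\R\chi(\tau)\e^{ij\tau}F(z_\tau)\diff\tau.
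\]
The proof of the next lemma is given in Appendix~\ref{app}.

\begin{lem}\label{lem:coefficients}
We have $\sum_{j\in\Z}[1]_j=1$. Moreover, uniformly in $F$ and $j\in\Z$,
\[
[F]_j=\frac{F'(0)}{\sigma\sqrt{2\pi}}\,j_+^{-3/2}+\Xi(F)\,j_+^{-5/2}+O\bigl(\norm F\langle j\rangle^{-7/2}\bigr),
\]
where $\Xi(F)$ is a fixed real linear combination of $F'(0)$, $F''(0)$ and $F'''(0)$.
\end{lem}

We obtain an equation which resembles those for the first-passage density of Brownian motion across a curve \cite{Durbin}. Here the curve is determined by the density itself.

\begin{prop}[General case]\label{prop:equation}
Let $w_{n,k}\coloneqq(n-k)_+^{-3/2}-n^{-3/2}$. There are $\alpha\in\R$ and a polynomial $\Pi$ of degree at most $2$ such that
\begin{equation}\label{eq:volterra}
a_n=\frac{\alpha}{n^{3/2}}-\frac{\Sigma_n}{\sigma\sqrt{2\pi}}+\frac{\Pi(\mu_n)+O(1)}{n^{5/2}},\qquad\text{where}\quad\Sigma_n\coloneqq\sum_{k\ge1}a_k(\mu_k-\mu_n)w_{n,k}.
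\end{equation}
\end{prop}

\begin{proof}
Define
\[
R(z)\coloneqq B(z)-\sum_{k\ge0}a_k\e^{z\mu_k}(1+\varepsilon_k(z)),\qquad F_k(z)\coloneqq\e^{z(\mu_k-\mu_n)}(1+\varepsilon_k(z))-1.
\]
The series converges normally near $\D$, because $\mu_k=m_k+O(1)$ and $\varrho\le1/6$. Also $R(0)=0$, by \eqref{eq:identity} at $z=0$. We evaluate \eqref{eq:identity} at $z_\tau$, multiply it by $\chi(\tau)\e^{in\tau-z_\tau\mu_n}/(2\pi)$ and integrate. This gives
\begin{equation}\label{eq:inverted}
\sum_{k\ge0}a_k\bigl([1]_{n-k}-[1]_n\bigr)+\sum_{k\ge0}a_k\bigl([F_k]_{n-k}-[F_k]_n\bigr)=\bigl[\e^{-z\mu_n}R\bigr]_n.
\end{equation}

\emph{The right-hand side.} We have $\norm{\e^{-z\mu_n}R}\le Cn^{1/4}$. Since $R(0)=0$, the derivative of $\e^{-z\mu_n}R$ at $0$ is $R'(0)$, and $\Xi(\e^{-z\mu_n}R)$ is a polynomial $\Pi(\mu_n)$ of degree at most $2$. By Lemma~\ref{lem:coefficients}, the right-hand side equals $\alpha n^{-3/2}+\Pi(\mu_n)n^{-5/2}+O(n^{-13/4})$, with $\alpha=R'(0)/(\sigma\sqrt{2\pi})$.

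\emph{The first sum.} We have $[1]_j=O(\langle j\rangle^{-7/2})$ and $\sum_j[1]_j=1$. By Proposition~\ref{prop:increments}, $|a_k-a_n|\le C|n-k|n^{-5/2}$ for $k\ge n/2$. So the first sum equals $a_n+O(n^{-5/2})$.

\emph{The second sum.} Write
\[
[F_k]_{n-k}-[F_k]_n=\frac{F_k'(0)}{\sigma\sqrt{2\pi}}\,w_{n,k}+E_k,\qquad F_k'(0)=\mu_k-\mu_n+O(1/\langle k\rangle).
\]
As $|w_{n,k}|\le Ckn^{-5/2}$ for $k\le n/2$, we have $\sum_k\langle k\rangle^{-5/2}|w_{n,k}|=O(n^{-5/2})$. Hence the first terms contribute $\Sigma_n/(\sigma\sqrt{2\pi})+O(n^{-5/2})$. We bound $E_k$ with Lemma~\ref{lem:coefficients} in three ranges.
\begin{itemize}
\item If $k\le n/2$, then $\norm{F_k}\le Cn^{1/4}$ and $|\Xi(F_k)|\le C\log^3n$. So $|E_k|\le Ckn^{-7/2}\log^3n+Cn^{-13/4}$.
\item If $n/2<k\le2n$, then $\norm{F_k}\le C\langle n-k\rangle/n$ by Proposition~\ref{prop:increments}. So $|E_k|\le Cn^{-1}\langle n-k\rangle^{-3/2}$.
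\item If $k>2n$, then $\norm{F_k}\le C(k/n)^{1/4}$. So $|E_k|\le C(k/n)^{1/4}n^{-5/2}$.
\end{itemize}
Since $a_k\le C\langle k\rangle^{-3/2}$, we get $\sum_ka_k|E_k|=O(n^{-5/2})$, and \eqref{eq:volterra} follows from \eqref{eq:inverted}.
\end{proof}

\subsection{Existence of an expansion}

\begin{prop}[General case]\label{prop:form}
We have $\alpha>0$, and there are $\alpha_1,\alpha_2,\alpha_3\in\R$ such that
\[
e_n\coloneqq\mu_n+\frac32\log n-\log\alpha=\frac{\alpha_1}{\sqrt n}+\frac{\alpha_2\log n+\alpha_3\log^2n}{n}+O\Bigl(\frac1n\Bigr).
\]
\end{prop}

\begin{proof}
We use \eqref{eq:volterra} several times, with increasing precision.

\emph{Step 1: A first bound.} By Proposition~\ref{prop:increments}, $|\mu_k-\mu_n|\le C|\log(k/n)|$ for $k,n\geq1$. Distinguishing $k\le n/2$, $n/2<k<n$ and $k\ge n$, we get $\Sigma_n=O(n^{-2})$. So $a_n=\alpha n^{-3/2}+O(n^{-2})$. By Lemma~\ref{lem:apriori}, this forces $\alpha>0$, and then
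\begin{equation}\label{eq:e_first}
e_n=O(n^{-1/2}),\qquad e_n=\frac{n^{3/2}a_n}\alpha-1+O(1/n),\qquad|e_{n+1}-e_n|\le C/n.
\end{equation}

\emph{Step 2: Decomposition of $\Sigma_n$.} For $k\ge1$, we write
\[
a_k(\mu_k-\mu_n)=\frac{3\alpha}2k^{-3/2}\log\frac nk+y_{n,k},\qquad y_{n,k}\coloneqq\frac32\bigl(a_k-\alpha k^{-3/2}\bigr)\log\frac nk+a_k(e_k-e_n).
\]
We also write
\[
w_{n,k}=\frac32kn^{-5/2}\1_{\{k<n\}}+n^{-3/2}W(k/n),
\]
where $W(t)=(1-t)^{-3/2}-1-\frac32t$ for $t<1$ and $W(t)=-1$ for $t\ge1$. This splits $\Sigma_n$ into four sums. Two of them are explicit. On the one hand, by the Euler--Maclaurin formula, for some constant $C_1$,
\[
\sum_{1\le k<n}k^{-1/2}\log\frac nk=4\sqrt n+C_1\log n+O(1).
\]
On the other hand, the function $\Theta(t)\coloneqq t^{-3/2}\log(1/t)W(t)$ is integrable on $(0,\infty)$ and has bounded variation on $(0,1/2]$ and on $[1,\infty)$. On $[1/2,1)$, it satisfies $|\Theta(t)|\le C(1-t)^{-1/2}$ and $|\Theta'(t)|\le C(1-t)^{-3/2}$. Therefore,
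\[
\sum_{k\ge1}k^{-3/2}\log\frac nk\,W(k/n)=n^{-1/2}\int_0^\infty\Theta(t)\diff t+O(1/n).
\]
We turn to $\sum_ky_{n,k}W(k/n)$, using \eqref{eq:e_first}.
\begin{itemize}
\item For $k\le n/2$, we have $|y_{n,k}|\le Ck^{-2}\log(n/k)$ and $|W(k/n)|\le C(k/n)^2$.
\item For $k\ge n$, we have $|y_{n,k}|\le Ck^{-2}\log(k/n)+Ck^{-3/2}n^{-1/2}$ and $|W(k/n)|=1$.
\item For $k=n-j$ with $1\le j<n/2$, we have $|y_{n,k}|\le Cjn^{-3}+Cn^{-3/2}|e_{n-j}-e_n|$ and $|W(k/n)|\le C(n/j)^{3/2}$.
\end{itemize}
So this sum is $O((1+X_n)/n)$, where
\[
X_n\coloneqq n\sum_{1\le j<n/2}j^{-3/2}|e_{n-j}-e_n|.
\]
The last of the four sums is a multiple of $Y_n\coloneqq\sum_{1\le k<n}k\,y_{n,k}$. We insert all this into \eqref{eq:volterra}, use \eqref{eq:e_first}, and note that $\Pi(\mu_n)=\Pi(\log\alpha-\frac32\log n)+o(1)$. We obtain constants $\alpha_1,C_2$ and a polynomial $\Pi_1$ of degree at most $2$ such that
\begin{equation}\label{eq:e_equation}
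e_n=\frac{\alpha_1}{\sqrt n}+\frac{\Pi_1(\log n)+C_2Y_n+O(1+X_n)}n.
\end{equation}

\emph{Step 3: Expansion of $Y_n$.} By \eqref{eq:e_first}, $Y_n=O(\log^2n)$ and $|e_{n-j}-e_n|\le C\min(j,\sqrt n)/n$ for $j<n/2$. The latter bound gives $X_n=O(n^{1/4})$. So \eqref{eq:e_equation} yields $e_n=\alpha_1n^{-1/2}+O(n^{-3/4})$. Consequently, for $k<n$,
\[
k\,y_{n,k}=\Bigl(\frac{3\alpha\alpha_1}{2k}+b_k\Bigr)\log\frac nk+\frac{\alpha\alpha_1}k+O\bigl(k^{-5/4}+(kn)^{-1/2}\bigr),
\]
where $b_k=O(k^{-5/4})$ does not depend on $n$. Summing over $k$ shows that $Y_n$ is a polynomial of degree at most $2$ in $\log n$, up to $O(1)$. Hence there are $\alpha_2,\alpha_3$ such that
\[
r_n\coloneqq e_n-\frac{\alpha_1}{\sqrt n}-\frac{\alpha_2\log n+\alpha_3\log^2n}n\qquad\text{satisfies}\qquad n|r_n|\le C(1+X_n).
\]

\emph{Step 4: Conclusion.} Let $\rho_n\coloneqq\max_{1\le k\le n}k|r_k|$. Since $|r_{k+1}-r_k|\le C/k$, we have for $j<n/2$
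\[
|e_{n-j}-e_n|\le Cjn^{-3/2}+C\min(j,\rho_n)/n.
\]
As $\sum_{j\geq1}j^{-3/2}\min(j,\rho)\le C\sqrt\rho$ for every $\rho\ge0$, this gives $X_n\le C+C\sqrt{\rho_n}$. The sequence $\rho_n$ is nondecreasing, so $\rho_n\le C+C\sqrt{\rho_n}$. Thus $\rho_n$ is bounded.
\end{proof}

\subsection{Computation of the constants}\label{sec:constants}

Now that the expansion is known to exist, the matching of singularities of \cite{BBD1,BBD2} becomes a proof.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In view of Corollary~\ref{cor:shape} and Proposition~\ref{prop:form}, it remains to compute $\alpha_1,\alpha_2,\alpha_3$. We use \eqref{eq:identity} for real $z\uparrow0$, with
\[
s\coloneqq\log\phi(z)=\frac{\sigma^2z^2}2\Bigl(1+\frac{\kappa z}{3\sigma^2}+O(z^2)\Bigr),\qquad
\sqrt s=-\frac{\sigma z}{\sqrt2}\Bigl(1+\frac{\kappa z}{6\sigma^2}+O(z^2)\Bigr).
\]
Both functions extend holomorphically to a neighborhood of $z=0$. Call a function of $z$ \emph{regular} if it equals a polynomial plus $O(|z|^3)$ as $z\uparrow0$. By Proposition~\ref{prop:form}, for $k\ge1$,
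\[
\frac{a_k\e^{z\mu_k}(1+\varepsilon_k(z))}{\alpha^{1+z}}=k^{-\frac32(1+z)}\left(1+(1+z)\Bigl(\frac{\alpha_1}{\sqrt k}+\frac{\alpha_2\log k+\alpha_3\log^2k}k\Bigr)+\tilde\varepsilon_k(z)\right),
\]
where $\tilde\varepsilon_k$ is holomorphic and $\norm{\tilde\varepsilon_k}\le C/k$. By \eqref{eq:identity}, the sum over $k\geq1$ of these terms with weights $\e^{-ks}$ is regular.

The contribution of the $\tilde\varepsilon_k$ is regular as well. Indeed, write $\e^{-ks}=1-ks+O(\min(ks,k^2s^2))$. The first two terms produce holomorphic functions of $z$, and the third produces $O(s^{3/2+3z/2})=O(|z|^3)$.

For the other terms, we use the classical expansion of the polylogarithm in terms of the Riemann zeta function,
\[
\sum_{k\ge1}\e^{-ks}k^{-b}=\Gamma(1-b)s^{b-1}+\sum_{l\ge0}\zeta(b-l)\frac{(-s)^l}{l!},\qquad b\notin\{1,2,\dots\},\quad0<s<2\pi,
\]
together with its first two derivatives in $b$. We apply it with $b=b_0+\frac32z$ and $b_0\in\{\frac32,2,\frac52\}$. In each case the series on the right is holomorphic in $z$; for $b_0=2$, the simple pole of $\zeta(b-1)$ is compensated by the factor $s$. Let
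\[
\Phi(z)\coloneqq\Gamma\Bigl(-\frac12-\frac{3z}2\Bigr)\sqrt s+(1+z)\alpha_1\Gamma\Bigl(-1-\frac{3z}2\Bigr)s=\Phi_1z+\Phi_2z^2+\cdots,
\]
which is holomorphic near $0$. We have shown that
\begin{equation}\label{eq:singular}
\Phi(z)\bigl(s^{3z/2}-1\bigr)+\Gamma\Bigl(-\frac32\Bigr)s^{3/2}\Bigl(\alpha_3(1+o(1))\log^2s-\alpha_2\log s\Bigr)
\end{equation}
is regular. Here $s^{3z/2}-1\sim\frac32z\log s$.

A regular function which is $o(z)$ is $O(z^2)$, and a regular function which is $o(z^2)$ is $O(|z|^3)$. Since \eqref{eq:singular} equals $(\frac32\Phi_1+o(1))z^2\log s$, we get $\Phi_1=0$. Then \eqref{eq:singular} is $o(z^2)$, hence $O(|z|^3)$. Dividing it by $z^3\log^2s$ gives $\alpha_3=0$. Dividing it by $z^3\log s$ then gives
\begin{equation}\label{eq:alpha2}
\frac32\Phi_2=\alpha_2\,\Gamma\Bigl(-\frac32\Bigr)\lim_{z\uparrow0}\frac{s^{3/2}}{z^3}=-\frac{\sqrt{2\pi}\,\sigma^3}3\,\alpha_2.
\end{equation}
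Finally, with $\gamma_{\mathrm E}$ the Euler constant,
\begin{align*}
\Gamma\Bigl(-\frac12-\frac{3z}2\Bigr)&=-2\sqrt\pi\Bigl(1-\frac32(2-\gamma_{\mathrm E}-2\log2)z+O(z^2)\Bigr),\\
\Gamma\Bigl(-1-\frac{3z}2\Bigr)&=\frac2{3z}\Bigl(1-\frac32(1-\gamma_{\mathrm E})z+O(z^2)\Bigr).
\end{align*}
So $\Phi_1=\sqrt{2\pi}\,\sigma+\alpha_1\sigma^2/3$, and $\alpha_1=-3\sqrt{2\pi}/\sigma$. With this value,
\[
\Phi_2=\sqrt{2\pi}\,\sigma\Bigl(3\log2-\frac52-\frac\kappa{6\sigma^2}\Bigr),
\]
and \eqref{eq:alpha2} gives $\alpha_2=\frac{9(5-6\log2)}{4\sigma^2}+\frac{3\kappa}{4\sigma^4}$. This proves \eqref{eq:position}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The BRW case}

We assume \eqref{eq:ass1}--\eqref{eq:ass3} and set $\nu\coloneqq\E[\sum_i\e^{\ell_i}\delta_{\ell_i}]$. This measure satisfies the assumptions of Section~\ref{sec:prelim}.

\begin{lem}[BRW case]\label{lem:BRW}
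The map \eqref{eq:T_BRW} is a KPP recursion.
\end{lem}

\begin{proof}
Define the law of a pair $(\cL,I)$ by $\widehat\E[F(\cL,I)]=\E[\sum_i\e^{\ell_i}F(\cL,i)]$, so that $\ell_I$ has law $\nu$. Fix a regular conditional distribution given $\ell_I$. Differentiating the product in \eqref{eq:T_BRW} along $u^t\coloneqq tu+(1-t)u'$ gives \ref{H1} with
\[
p(x,y)=\widehat\E\Bigl[1-\int_0^1\prod_{j\ne I}\bigl(1-u^t(x-\ell_j)\bigr)\diff t\;\Big|\;\ell_I=y\Bigr].
\]
In the setting of \ref{H2}, the variable under the expectation is at most $(A\e^{-(1-\eta)x}\sum_j\e^{(1-\eta)\ell_j})^\eta$. So \ref{H2} follows from \eqref{eq:ass3}. As $\P(N\ge2)>0$, there is $L$ such that the event $\mathcal E=\{|\ell_I|\le L,\ \max_{j\ne I}\ell_j\ge-L\}$ has positive probability. In the setting of \ref{H3} we have $u^t\ge ta$ on $(-\infty,0]$. So \ref{H3} holds with $p_0(y)=\frac a2\widehat\P(\mathcal E\mid\ell_I=y)\1_{\{|y|\le L\}}$.
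\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:max} and~\ref{thm:free}]
Let $u_n$ be one of the two fronts in \eqref{eq:two_fronts}. We have
\[
u_n(x)=1-\E\Bigl[\prod_{|w|=n}\bigl(1-u_0(x-V(w))\bigr)\Bigr]\ge\E[u_0(x-M_n)].
\]
By \eqref{eq:Aidekon}, the sequence $M_n-m_n$ is tight, so $\inf_nu_n(m_n+x)\to1$ as $x\to-\infty$. Hence Theorem~\ref{thm:general} applies. Applying it to the first front and comparing with \eqref{eq:Aidekon}, we see that $\omega$ is a translate of $1-\E[\exp(-C_\star\e^{-x}D_\infty)]$. In particular, $\omega$ is Lipschitz and decreases from $1$ to $0$.

We now extend \eqref{eq:shape} behind the front. Let $\tilde u_n\coloneqq u_n(\mu_n+\cdot)$, $H\coloneqq\1_{(-\infty,0)}$ and $\underline u\coloneqq\min(H,\inf_n\tilde u_n)$. Then $\underline u\le\omega$ and $\underline u(x)\to1$ as $x\to-\infty$. If $u,u'\ge\underline u$, then
\[
|\cT u-\cT u'|(x)\le\E\Bigl[\sum_i|u-u'|(x-\ell_i)\prod_{j\ne i}\bigl(1-\underline u(x-\ell_j)\bigr)\Bigr].
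\]
By dominated convergence, both $\E[\sum_i\prod_{j\ne i}(1-\underline u(x-\ell_j))]$ and $\E[\sum_i\prod_{j\ne i}(1-\underline u(x+\ell_i-\ell_j))]$ tend to $\P(N=1)<1$ as $x\to-\infty$. So there are $\rho<1$ and $L>0$ such that
\begin{align}
\sup_{x\le-L}|\cT u-\cT u'|(x)&\le\rho\norm{u-u'}_\infty,\label{eq:contr_sup}\\
\norm{\cT u-\cT u'}_1&\le\rho\norm{u-u'}_1+\E[N]\int_{-L}^\infty|u-u'|.\label{eq:contr_L1}
\end{align}
Note that $\tilde u_{n+1}$ is the translate of $\cT\tilde u_n$ by $\mu_{n+1}-\mu_n=O(1/\langle n\rangle)$.

We first apply \eqref{eq:contr_L1} to $\tilde u_n$ and $H$. Since $\norm{\cT H-H}_1=\E[|M_1|]<\infty$, we get $\norm{\tilde u_{n+1}-H}_1\le\rho\norm{\tilde u_n-H}_1+C$. So $\norm{\tilde u_n-H}_1$ is bounded, and $\norm{\omega-H}_1<\infty$ by Fatou's lemma. Next, we apply \eqref{eq:contr_sup} and \eqref{eq:contr_L1} to $\tilde u_n$ and $\omega=\cT\omega$, and we use \eqref{eq:shape} on the right of $-L$. For $q\in\{1,\infty\}$, this gives $\norm{\tilde u_{n+1}-\omega}_q\le\rho\norm{\tilde u_n-\omega}_q+C/\langle n\rangle$. Therefore,
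\[
\norm{\tilde u_n-\omega}_\infty+\norm{\tilde u_n-\omega}_1=O(1/n).
\]
As $\omega$ is Lipschitz, the uniform bound and \eqref{eq:position} give the claims on the distribution function of $M_n$ and on the Laplace transform of $Z_n(\beta)$. For the means, note that $u_n$ is the tail function of $M_n$ or of $(\log Z_n(\beta)+\mathsf G)/\beta$, where $\mathsf G$ is an independent standard Gumbel variable. The means of two integrable random variables differ by at most the $L^1$ distance between their tail functions. The $L^1$ bound and \eqref{eq:position} thus conclude the proof.
\end{proof}

\subsection{The integro-differential case}

\begin{proof}[Proof of Theorem~\ref{thm:KPP}]
Let $r\coloneqq f'(0)$, which is positive since $\int_0^1f'=0$. Let $\cT_t$ be the flow of \eqref{eq:KPP} on $\cU$, and set $\cT\coloneqq\cT_1$ and $\nu(\diff y)\coloneqq\e^{r+y}\P(X_1\in\diff y)$. For $u,u'\in\cU$, the Feynman--Kac formula gives
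\begin{equation}\label{eq:FK}
(\cT_tu-\cT_tu')(x)=\e^{rt}\,\E\Bigl[(u-u')(x-X_t)\exp\Bigl(-\int_0^tq(t-s,x-X_s)\diff s\Bigr)\Bigr],
\end{equation}
where $q(s,\cdot)\coloneqq\int_0^1\bigl(r-f'(\theta\cT_su+(1-\theta)\cT_su')\bigr)\diff\theta$. We have $0\le q(s,\cdot)\le C(\cT_su+\cT_su')$.

\emph{Step 1: $\cT$ is a KPP recursion.} By \eqref{eq:FK}, \ref{H1} holds with
\[
p(x,y)=\E\Bigl[1-\exp\Bigl(-\int_0^1q(1-s,x-X_s)\diff s\Bigr)\;\Big|\;X_1=y\Bigr].
\]
Taking $u'=0$ in \eqref{eq:FK}, we also get
\begin{equation}\label{eq:flow_bounds}
c\,\E[u(x-X_s)]\le\cT_su(x)\le C\,\E[u(x-X_s)],\qquad s\in[0,1].
\end{equation}
In the setting of \ref{H2}, with $\eta=1/2$, the upper bound gives $q(s,x)\le C\e^{-x/2}$. Hence $\int p(x,y)\nu(\diff y)\le C\e^{-x/2}\int_0^1\E[\e^{X_1+X_s/2}]\diff s$, and \ref{H2} holds. In the setting of \ref{H3}, the lower bound shows that $\cT_su\ge c$ on some half-line $(-\infty,-L]$, for all $s\in[0,1]$. There $q\ge c$, because $f'<r$ on $(0,1]$. So \ref{H3} holds with $p_0(y)=c\,\P(\sup_{s\le1}|X_s|\le L'\mid X_1=y)\1_{\{|y|\le L'\}}$, for $L'$ large.

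\emph{Step 2: The lower bound.} For small $\varepsilon$ and large $L$, we have $f(u)\ge ru(1-u/\varepsilon)$ on $[0,1]$ and $u(0,\cdot)\ge\varepsilon$ on $(-\infty,-L)$. Let $M_t$ be the maximum of the branching process in which particles move like $X$ and split in two at rate $r$. By McKean's representation, $\varepsilon\P(M_t>x+L)$ solves \eqref{eq:KPP} with the nonlinearity $ru(1-u/\varepsilon)$. By comparison, it is a lower bound for $u(t,x)$. At integer times, this branching process is a BRW which satisfies \eqref{eq:ass1}--\eqref{eq:ass3}. So \eqref{eq:Aidekon} implies \eqref{eq:lower}, and Theorem~\ref{thm:general} applies to $u_n=u(n,\cdot)$.

\emph{Step 3: Real times.} For $s\geq0$, the function $\cT_s\omega$ is a fixed point of $\cT$, and it is a wave by \eqref{eq:flow_bounds}. By uniqueness of waves, $\cT_s\omega=\omega(\cdot-\tau(s))$ for a unique real number $\tau(s)$. The function $\tau$ is additive and $\tau(1)=0$. It is bounded on $[0,1]$, by \eqref{eq:flow_bounds} again. Hence $\tau=0$, and $\omega$ is stationary. Finally, \eqref{eq:FK} and \eqref{eq:shape} give, for $s\in[0,1]$,
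\[
|u(n+s,\mu_n+x)-\omega(x)|\le C\,\E\bigl[\abs{u_n(\mu_n+x-X_s)-\omega(x-X_s)}\bigr]\le\frac C{\langle n\rangle}\e^{-(1-\lambda)x}.
\]
The result follows with $\mu(t)=\mu_{\lfloor t\rfloor}$, since $\fm(t)-\fm(\lfloor t\rfloor)=O(1/t)$.
\end{proof}

\appendix

\section{Expansion of a Fourier integral}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:coefficients}]
The numbers $[1]_j$ are the Fourier coefficients of the smooth function $\chi$, which is supported in $(-\pi,\pi)$. So their sum is $\chi(0)=1$.

The function $\xi\mapsto F(z(\xi))$ is holomorphic and bounded by $\norm F$ on a fixed disc. We take the support of $\chi$ so small that $\sqrt{i\tau}$ stays in the concentric disc of half the radius. There,
\[
F(z(\xi))=\sum_{l=0}^8F_{(l)}\xi^l+\xi^9\widetilde F(\xi),
\]
where the $F_{(l)}$, the function $\widetilde F$ and its first four derivatives are bounded by $C\norm F$. With $\xi=\sqrt{i\tau}$, the last term is a $C^4$ function of $\tau$ with norm at most $C\norm F$. So it contributes $O(\norm F\langle j\rangle^{-4})$ to $[F]_j$. The terms with even $l$ are smooth in $\tau$, and the same bound holds for them.

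For odd $l$, the function $(i\tau)^{l/2}$ is the Fourier transform of the tempered distribution $t_+^{-1-l/2}/\Gamma(-l/2)$. Moreover, all derivatives of high order of $(1-\chi(\tau))(i\tau)^{l/2}$ are integrable, so its inverse Fourier transform decreases rapidly away from the origin. Hence
\[
\frac1{2\pi}\int_\R\chi(\tau)\e^{ij\tau}(i\tau)^{l/2}\diff\tau=\frac{j_+^{-1-l/2}}{\Gamma(-l/2)}+O(\langle j\rangle^{-4}).
\]
It remains to note that $F_{(1)}=-\sqrt2F'(0)/\sigma$, that $\Gamma(-1/2)=-2\sqrt\pi$, and that $\Xi(F)\coloneqq F_{(3)}/\Gamma(-3/2)$ is a real linear combination of $F'(0)$, $F''(0)$ and $F'''(0)$.
\end{proof}

\end{document}
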